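\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\prox}{\mathbf{prox}}
\newcommand{\dotp}[1]{\langle #1\rangle}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\Min}{minimize}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\title{Tilting at Saddles: Linear Convergence to Local Minimizers\\
in Smoothed Nonsmooth Nonconvex Optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a small random linear perturbation makes it possible to compute
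local minimizers to high precision. The objective is a smooth nonconvex loss in
$n$ variables plus block separable, piecewise smooth regularizers, and its linear
term has been perturbed by noise of size $\sigma$. We run the proximal-gradient
method while a second linear term performs a slow random walk that ends at zero.
With high probability, the method then converges linearly to a strict local
minimizer of the perturbed problem. For smooth problems, and for $\ell_0$,
$\ell_\alpha$ ($0<\alpha<1$) and finite-set regularizers, it comes within distance
$\epsilon$ of the minimizer in $\mathrm{poly}(n,1/\sigma)\log(1/\epsilon)$ steps.
For $\ell_1$, bound constraints and firm thresholding, the bound has an additional
quasi-polynomial term that does not depend on $\epsilon$. The same argument gives a
smoothed polynomial-time algorithm for exact combinatorial local search, including
local Max-Cut on arbitrary graphs.
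\end{abstract}

\section{Introduction}

The complexity theory of nonconvex optimization mostly promises approximate
stationarity, at a cost polynomial in the inverse tolerance. Users want more: a
point that is really a local minimizer, computed to many digits. In this paper we
ask when that stronger goal can be met for problems of the form
\begin{equation}\label{eq:problem}
\Min_{x\in\cH_1\times\cdots\times\cH_m}\quad F(x):=f(x)+\sum_{j=1}^m r_j(x_j).
\end{equation}
Here the $\cH_j$ are Euclidean spaces of total dimension $n$, the loss $f$ is
smooth, and the regularizers $r_j$ are lower semicontinuous. Nothing is assumed
convex. Sparse estimation and generalized low rank models~\cite{UHZB} are the
standard examples.

Bolte, Sabach and Teboulle~\cite{BST} introduced PALM for~\eqref{eq:problem}.
Davis, Edmunds and Udell~\cite{DEU} made it stochastic and asynchronous. Their
method, SAPALM, reduces a squared stationarity residual at the rate $O(1/T)$ when
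the noise is summable. They list saddle avoidance as one reason to inject noise, but
their theory does not distinguish saddles from minimizers. Later work on asynchrony
sharpened the dependence on the delays; see~\cite{CCT} for the convex case.

In the worst case, much stronger guarantees are out of reach. For losses with
Lipschitz gradient, finding an $\epsilon$-stationary point takes a number of queries
polynomial in $1/\epsilon$~\cite{CDHS}, even in the plane~\cite{HZ}. Computing a KKT
point of a quadratic over a box is CLS-complete~\cite{FGHS}. Finding a local
minimizer of a quadratic over a polytope is NP-hard~\cite{AZ}.

Two lines of work avoid these obstacles. The first uses noise to escape strict
saddles~\cite{GHJY,JNGKJ,DDD}. It finds approximate second-order stationary points in
$\mathrm{poly}(1/\epsilon)$ steps, but needs a quantitative assumption on the
landscape to conclude that they are near minimizers. The second studies the
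\emph{tilted} objectives
\[
F_v(x):=F(x)-\dotp{v,x}.
\]
For semialgebraic $F$ and almost every $v$, the critical points of $F_v$ are
nondegenerate~\cite{DIL}, and under regularity assumptions standard methods converge
only to local minimizers~\cite{DD,DDJ}; see~\cite{Li,LH} for what happens without
regularity. These results give no polynomial bound on the running time. Quantitative
forms of Sard's theorem~\cite{YC} do not supply one, because they control all
critical points at once and lose a factor exponential in $n$.

The missing statement is a \emph{smoothed complexity} bound in the sense of Spielman
and Teng~\cite{ST}. An adversary chooses $F$, nature draws a small tilt $v$, and the
algorithm, which sees only $F_v$, must find a local minimizer of $F_v$. The
difficulty is that $F_v$ may have exponentially many critical points, so a random
tilt need not make all of them well conditioned. We show how to reach one that is.

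\paragraph{Contributions.}
Theorem~\ref{thm:main} shows that the proximal-gradient method, driven by slowly
varying noise, converges linearly to a strict local minimizer of $F_v$. The
contraction factor is $1-1/\mathrm{poly}$. The cost of entering the linear regime is
polynomial if the proximal maps are smooth apart from jumps, and quasi-polynomial if
they also have corners. We assume no strict saddle property, strict complementarity,
error bound or semialgebraicity. To our knowledge this is the first smoothed bound
that is polynomial in the dimension and in $\log(1/\epsilon)$ for general nonconvex
minimization, even when there is no regularizer. (Such a bound is known for bilinear
zero-sum games~\cite{AS}.) Theorem~\ref{thm:discrete} is the discrete counterpart: it
finds exact local optima in smoothed polynomial time for every efficiently
searchable neighborhood on a subset of $\{0,1\}^n$.

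Several ingredients have precedents. Following a solution along a random path of
instances is the strategy of Beltr\'an and Pardo~\cite{BP} for polynomial systems.
Isolation lemmas~\cite{MVV,BV} show that a \emph{global} optimum is stable under
random linear weights; our Lemma~\ref{lem:gain} is a substitute for the local optimum
that an algorithm finds. We also use the improve-or-localize principle
of~\cite{JNGKJ}, and a union bound weighed against a codimension, as in~\cite{ER}.
The new idea is to use the decrease of the objective along a random walk of tilts as
a budget that limits how often the current solution can be degenerate.

\paragraph{Notation.}
Let $r(x)=\sum_j r_j(x_j)$. Multiplying the objective by a stepsize
$\gamma\le 1/(2L)$, where $L$ bounds $\|\nabla^2f\|$, we take the stepsize to be $1$.
After translations, the starting point is $0$ and $F(0)=0$. The set
\[
\prox_r(y):=\operatorname*{argmin}_x\ \bigl\{r(x)+\tfrac12\|x-y\|^2\bigr\}
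\]
is assumed nonempty, and all selections are measurable. Put $S(x)=x-\nabla f(x)$. A
\emph{step} on $F_w$ from $x\in\dom r$ computes
\[
y^+=S(x)+w,\qquad x^+\in\prox_r(y^+).
\]
Since $\|\nabla^2 f\|\le\frac12$, the map $S$ is $\frac32$-Lipschitz, and the usual
descent inequality reads
\begin{equation}\label{eq:descent}
F_w(x^+)\le F_w(x)-\tfrac14\|x^+-x\|^2 .
\end{equation}
Adding two optimality inequalities shows that $\prox_r$ is monotone, whether or not
$r$ is convex. Balls are closed, and $d_{\rm TV}$ is total variation distance.

\section{Algorithm Description}

Algorithm~\ref{alg:walk} solves a sequence of nearby problems to low accuracy. The
last of these is the problem of interest.

\begin{algorithm}[ht]
\caption{Proximal gradient with a walking tilt}\label{alg:walk}
\begin{algorithmic}[1]
\Require the perturbed objective $F_v$ and parameters $T,s,N,\eta$
\State Draw $K$ uniformly from $\{T+1,\dots,2T\}$ and independent
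$\xi^1,\dots,\xi^K\sim\mathcal N(0,I)$
\State $x^{-1}\gets0$
\For{$k=0,\dots,K$} \Comment{stage $k$}
  \State $v^k\gets v-s(\xi^{k+1}+\dots+\xi^K)$ \Comment{so $v^K=v$}
  \State $z\gets$ the result of $N$ steps on $F_{v^k}$ from $x^{k-1}$ \label{ln:probe}
  \State $z\gets$ the best of $z,x^{-1},x^0,\dots,x^{k-1}$ for $F_{v^k}$ \label{ln:pool}
  \State $(y^k,x^k)\gets\textsc{Descend}(v^k,z)$
\EndFor
\State Take steps on $F_v$ from $x^{(0)}=x^K$, producing $x^{(1)},x^{(2)},\dots$ \label{ln:final}
\end{algorithmic}
\end{algorithm}

The routine $\textsc{Descend}(w,z)$ takes steps on $F_w$ from $z$ until one has length
at most $\eta$, and returns the last pair $(y,x)=(y^+,x^+)$. Thus
\begin{equation}\label{eq:output}
x\in\prox_r(y),\qquad \|S(x)+w-y\|\le2\eta,\qquad F_w(x)\le F_w(z).
\end{equation}
By~\eqref{eq:descent}, it uses at most $1+4(F_w(z)-F_w(x))/\eta^2$ steps.

Three points about the method deserve attention.
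\begin{itemize}
\item \emph{Access.} Each $F_{v^k}$ differs from $F_v$ by a known linear function. The
algorithm does not need to know $F$ or $v$ separately.
\item \emph{Noise.} The injected gradient noise $v-v^k$ is a random walk that ends at
zero. It is strongly correlated from stage to stage.
\item \emph{Memory.} Line~\ref{ln:pool} lets the method return to any earlier solution.
\end{itemize}

\subsection{Assumptions on the Loss, Regularizers, and Perturbation}

A single integer $\Lambda\ge\max\{n,2\}$ bounds all the data. Each assumption remains
true when $\Lambda$ is increased.

\begin{assumption}[Smoothness and Growth]\label{as:loss}
The loss is $C^2$ near the convex hull of $\dom r$. On that hull,
$\|\nabla^2f\|\le\frac12$ and $\nabla^2f$ is $\Lambda$-Lipschitz. Moreover,
$F(x)\ge\|x\|^2/\Lambda-\Lambda$ for all $x$.
\end{assumption}

\begin{assumption}[Piecewise Smooth Proximal Maps]\label{as:reg}
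Each block has a set $\Sigma_j$ of \emph{breakpoints}. It is empty unless
$\dim\cH_j=1$, and its points are more than $1/\Lambda$ apart. Whenever
$\bar x\in\prox_{r_j}(\bar y)$, there is a $\Lambda$-Lipschitz map $P_j$ on the ball
$U$ of radius $1/\Lambda$ about $\bar y$ such that:
\begin{enumerate}
\item[(a)] if $y\in U$, $x\in\prox_{r_j}(y)$ and $\|x-\bar x\|\le1/\Lambda$, then
$x=P_j(y)$;
\item[(b)] on each component of $U\setminus\Sigma_j$, the map $P_j$ has a symmetric,
positive semidefinite, $\Lambda$-Lipschitz Jacobian.
\end{enumerate}
\end{assumption}

For $\bar x\in\prox_r(\bar y)$, we call the product $P=(P_1,\dots,P_m)$ the
\emph{branch} at $(\bar y,\bar x)$. Condition (a) says that the proximal map either
follows the branch or jumps by more than $1/\Lambda$.

\begin{assumption}[Perturbation]\label{as:noise}
The tilt $v$ is independent of the algorithm's randomness, $\EE\|v\|^2\le\Lambda$, and
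$d_{\rm TV}(v,v+h)\le\Lambda\|h\|$ for all $h\in\RR^n$.
\end{assumption}

Assumption~\ref{as:noise} holds for $\mathcal N(0,\sigma^2I)$ and for the uniform law
on $[-\sigma,\sigma]^n$ once $\Lambda\ge\max\{n\sigma^2,\sqrt n/\sigma\}$. The growth
condition holds if $\dom r$ has diameter $R$ and $\Lambda\ge R-\inf F$.

Let $q$ be the number of blocks with $\Sigma_j\neq\emptyset$. We use the parameters
\begin{equation}\label{eq:params}
\begin{gathered}
p=\lceil\log_2(q+1)\rceil,\qquad Q=\Lambda^{10},\\
s=Q^{-10p-14},\qquad T=\Lambda^{-8}s^{-2},\qquad N=Q^4,\qquad \eta=Q^{-5}s.
\end{gathered}
\end{equation}
Note that $Q\ge1024$.

\subsection{Algorithm Features}

\paragraph{Which Regularizers Are Covered?}
The following satisfy Assumption~\ref{as:reg} with \emph{no breakpoints}.
\begin{enumerate}
\item \textbf{No regularizer.} The branch is the identity.
\item \textbf{Finite sets} whose points are more than $1/\Lambda$ apart. The branch is
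constant.
\item \textbf{The $\ell_0$ and group $\ell_0$ penalties} $\lambda1_{\{x_j\ne0\}}$, with
$\sqrt{2\lambda}>1/\Lambda$. The branch is zero or the identity.
\item \textbf{The penalty $\lambda|x|^\alpha$, $0<\alpha<1$.} A positive proximal point
satisfies $y=x+\lambda\alpha x^{\alpha-1}$ and $x^{2-\alpha}\ge2\lambda(1-\alpha)$. At
such a point $dy/dx\ge\frac12$, and the branch is the local inverse.
\end{enumerate}
Scalar regularizers whose proximal map is continuous with finitely many affine pieces
satisfy it \emph{with breakpoints}, for $\Lambda$ large enough. These include $\ell_1$,
interval constraints and, for small stepsizes, SCAD and firm thresholding. In
particular, the two matrix factorization problems tested in~\cite{DEU} are covered
once the factors are confined to a box.

\paragraph{What Does the Walk Do?}
Changing the tilt by a centered increment leaves the expected objective value at the
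current point unchanged. Reoptimizing can only lower it. The total expected decrease
over all stages is therefore bounded, and a typical stage gains only $O(Qs^2)$. Near a
saddle, a flat direction or a jump, a fresh increment would yield much more. Hence the
solution at a typical stage has none of these defects.

\section{Convergence Theorem}

\paragraph{Measuring Convergence.}
We measure the distance from the iterates to an exact local minimizer of $F_v$. The
perturbation is fixed in advance, so the target accuracy may be arbitrarily small in
comparison with it. The main result follows; Section~\ref{sec:analysis} proves it.

\begin{theorem}[Smoothed Linear Convergence]\label{thm:main}
Suppose Assumptions~\ref{as:loss}--\ref{as:noise} hold, and run
Algorithm~\ref{alg:walk} with the parameters~\eqref{eq:params}. With probability at
least $1-1/\Lambda$ over $v$ and the algorithm's randomness, there is a point $x^*$
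such that the following hold.
\begin{enumerate}
\item \textbf{Local minimality.} For all $x$ near $x^*$,
\[
F_v(x)\ge F_v(x^*)+Q^{-10}\|x-x^*\|^2 .
\]
\item \textbf{Linear convergence.} For all $i\ge0$,
\[
\|x^{(i)}-x^*\|\le\Bigl(1-\frac1{2Q^4}\Bigr)^i .
\]
\item \textbf{Cost of the walk.} Stages $0,\dots,K$ use at most $Q^{20p+41}$ steps in
total.
\end{enumerate}
\end{theorem}

\paragraph{Effects of Dimension and Breakpoints.}
The number of steps needed to come within $\epsilon$ of a strict local minimizer is
at most
\[
\Lambda^{O(1+\log(1+q))}+\Lambda^{O(1)}\log(1/\epsilon),
\]
with absolute constants in the exponents. For Gaussian or uniform noise of size
$\sigma\le1$ and failure probability $\delta$, one may take $\Lambda$ polynomial in
$n$, $1/\sigma$, $1/\delta$ and the constants of $f$ and $r$. The bound is polynomial
when $q=O(1)$, which includes all smooth problems and examples 1--4 above. It is
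quasi-polynomial in general. The coefficient of $\log(1/\epsilon)$ is always
polynomial.

\subsection{Combinatorial Local Search}

On a finite set every point is a local minimizer in the topological sense, and the
useful notion refers to a neighborhood structure. Let $X\subseteq\{0,1\}^n$, let
$F:X\to\RR$ be arbitrary, and give each $x\in X$ a set of neighbors in $X$. We are
given a point of $X$. An \emph{oracle call} takes $x$ and $w$ and returns a best
neighbor of $x$ for $F_{v+w}$, together with the change in value.

\begin{theorem}[Smoothed Polynomial Local Search]\label{thm:discrete}
Suppose $d_{\rm TV}(v,v+h)\le\|h\|/\sigma$ for all $h$, and
$\EE[\max_XF_v-\min_XF_v]\le\Delta$. For each $\delta\in(0,1)$ there is an algorithm
that makes
\[
O\bigl(n(\Delta/\sigma+\sqrt n)^2\delta^{-4}\bigr)
\]
oracle calls and, with probability at least $1-\delta$, returns a point that has no
improving neighbor for $F_v$.
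\end{theorem}

The proof is in Appendix~\ref{app:discrete}. For Max-Cut, take $X$ to be the edge
indicator vectors of cuts. If the weights lie in $[-1,1]$ and receive Gaussian noise
of variance $\sigma^2$, then $\Delta=n(1+\sigma)$ is admissible. On every graph, we
thus find in smoothed polynomial time a cut that cannot be improved by moving up to
any fixed number of vertices.

\emph{Approximate} local optima can be found in polynomial time without
smoothing~\cite{OPS}. For exact local Max-Cut, the bounds we know concern the standard
FLIP algorithm. They are polynomial on complete graphs~\cite{ABPW} and
quasi-polynomial on general graphs~\cite{ER,CGVYZ}. With three-vertex moves, standard
local search can take superpolynomial smoothed time~\cite{MS}.
Theorem~\ref{thm:discrete} concerns a different algorithm, so it does not bound the
running time of FLIP. It also requires a perturbation law that is stable under small
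shifts, whereas those upper bounds allow arbitrary bounded densities.

\section{Convergence Analysis}\label{sec:analysis}

\subsection{The Gain of the Walk}

The algorithm samples its walk backward from $v$. We analyze the \emph{forward model}
instead. There $v^0$ has the law of $v$,
\[
v^k=v^{k-1}+s\xi^k\qquad(k\ge1),
\]
and $v^0,K,\xi^1,\xi^2,\dots$ are independent. The stages are computed as in
Algorithm~\ref{alg:walk} and continue past $K$.

\begin{lemma}[Reversing the Walk]\label{lem:reverse}
The laws of $(K,v^0,\dots,v^K)$ in Algorithm~\ref{alg:walk} and in the forward model
differ in total variation by at most $\Lambda s\sqrt{2nT}\le1/(2\Lambda)$.
\end{lemma}
\begin{proof}
Condition on $K$ and $\xi^1,\dots,\xi^K$, and put $h=s(\xi^1+\dots+\xi^K)$. In both
models the walk is the same function of $v^0$. The law of $v^0$ is that of $v-h$ in one
model and that of $v$ in the other. The distance is therefore at most
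$\Lambda\EE\|h\|\le\Lambda s\sqrt{2nT}\le\sqrt2\Lambda^{-5/2}\le1/(2\Lambda)$.
\end{proof}

Probabilities now refer to the forward model unless stated otherwise. For $k\le l$,
define the \emph{gain}
\[
G(k,l):=F_{v^l}(x^k)-F_{v^l}(x^l).
\]
It is nonnegative by line~\ref{ln:pool} and~\eqref{eq:output}.

\begin{lemma}[Gain and Stability]\label{lem:gain}
We have $\sum_{k=0}^{2T}\EE\,G(k-1,k)\le\Lambda^2$. If $W\in\{1,\dots,T\}$ and
$t=s\sqrt W$, then
\begin{gather}
\EE\,G(K-W,K)\le Qt^2,\qquad \EE\,G(K,K+W)\le Qt^2,\label{eq:gain}\\
\EE\|x^K-x^{K-W}\|\le6Qt.\label{eq:stable}
\end{gather}
\end{lemma}
\begin{proof}
Since $F_{v^k}(x^k)\le F_{v^k}(0)=0$, the growth condition gives
$\|x^k\|\le\Lambda(1+\|v^k\|)$. Hence all expectations below are finite. The growth
condition also gives $\inf F_w\ge-\Lambda-\Lambda\|w\|^2/4$. For $k\le3T$ we have
$\EE\|v^k\|^2\le\Lambda+3nTs^2\le2\Lambda$, and so
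\[
e_k:=\EE\,F_{v^k}(x^k)\in[-\Lambda^2,0].
\]
Put $e_{-1}=0$. For $0\le k\le l$, the increment $v^l-v^k$ is centered and independent
of $x^k$. Therefore
\[
\EE\,G(k,l)=e_k-e_l,
\]
and this also holds for $k=-1$. Telescoping proves the first claim. The sum of
$e_k-e_{k+W}$ over $T$ consecutive values of $k\in[0,2T]$ is at most $W\Lambda^2$. Since
$K$ is uniform and independent of the stages, and $W\Lambda^2/T=Qt^2$, we
obtain~\eqref{eq:gain}.

Let $d=x^{K-W}-x^K$ and $g=v^{K+W}-v^K$. For the tilt $v^{K+W}$, the point $x^{K+W}$ is
at least as good as $x^{K-W}$. Thus
\[
G(K,K+W)\ge F_{v^{K+W}}(x^K)-F_{v^{K+W}}(x^{K-W})=-G(K-W,K)+\dotp{g,d}.
\]
Both gains are nonnegative, so their sum is at least $\max\{\dotp{g,d},0\}$. The vector
$g\sim\mathcal N(0,t^2I)$ is independent of $d$. Taking expectations gives
$t\,\EE\|d\|/\sqrt{2\pi}\le2Qt^2$, which implies~\eqref{eq:stable}.
\end{proof}

\subsection{The Last Stage Is Nondegenerate}

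Let $P$ be the branch at $(y^K,x^K)$. We consider three properties.
\begin{enumerate}
\item[(R1)] \textbf{No nearby breakpoint:} $\dist(y^K_j,\Sigma_j)>Q^5s$ for all $j$.
\item[(R2)] \textbf{No nearby jump:} $\prox_r(y)=\{P(y)\}$ whenever $\|y-y^K\|\le s/2$.
\item[(R3)] \textbf{No flat or unstable direction:} every eigenvalue of $BJ$ is less
than $1-1/N$, where $B=I-\nabla^2f(x^K)$ and $J=DP(y^K)$.
\end{enumerate}
Under (R1), the matrix $J$ exists and is symmetric positive semidefinite. Since
$\frac12I\preceq B\preceq\frac32I$, the matrix $BJ$ is similar to $B^{1/2}JB^{1/2}$. Its
eigenvalues are therefore real and nonnegative.

The next three lemmas are proved in the appendix.

\begin{lemma}[Breakpoints]\label{lem:break}
Property (R1) fails with probability at most $2pQ^{-2}$.
\end{lemma}

\begin{lemma}[Jumps and Flat Directions]\label{lem:probe}
Outside an event of probability at most $7Q^{-2}$, property (R1) implies (R2) and (R3).
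\end{lemma}

\begin{lemma}[Local Convergence]\label{lem:local}
If (R1)--(R3) hold, then conclusions 1 and 2 of Theorem~\ref{thm:main} hold for the
steps on $F_{v^K}$ from $x^K$.
\end{lemma}

Lemma~\ref{lem:probe} uses the gain of a single stage. A nearby breakpoint need not
produce a large gain, so Lemma~\ref{lem:break} uses~\eqref{eq:stable} at $p$ different
scales and halves the number of offending coordinates at each one. This is the only
source of the quasi-polynomial term.

\subsection{Proof of Theorem~\ref{thm:main}}

Stage $k$ uses at most $N+1+4G(k-1,k)/\eta^2$ steps. By Lemma~\ref{lem:gain} and
Markov's inequality, $\sum_{k=0}^{2T}G(k-1,k)\le\Lambda^2Q^2$ with probability at least
$1-Q^{-2}$. On this event, stages $0,\dots,K$ use at most
\[
3T(N+1)+4\Lambda^2Q^{12}s^{-2}\le Q^{13}s^{-2}=Q^{20p+41}
\]
steps. Combine this with Lemmas~\ref{lem:break}--\ref{lem:local}. In the forward model,
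all three conclusions hold for the tilt $v^K$, except with probability
\[
(2p+8)Q^{-2}\le\frac1{2\Lambda},
\]
where we used $p\le n\le\Lambda$. The whole run is determined by $(K,v^0,\dots,v^K)$,
and $v^K=v$ in Algorithm~\ref{alg:walk}. By Lemma~\ref{lem:reverse}, the algorithm
fails with probability at most $1/\Lambda$. \qed

\section{Discussion}

\paragraph{Unperturbed Problems.}
If the input is not random, the user can draw a small $v$. Theorem~\ref{thm:main} then
gives a backward error guarantee for every $F$ in the class: the limit $x^*$ is an exact
local minimizer of a nearby problem. In particular, $v$ is a Fr\'echet subgradient of
$F$ at $x^*$.

\paragraph{Asynchronous and Stochastic Inner Solvers.}
The proofs of conclusions 1 and 2 use \textsc{Descend} only
through~\eqref{eq:output}. They apply to any routine with these properties whose
behavior does not depend on $K$ or on future tilts. For example, one may first run
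SAPALM, keep its output if the objective has improved, and finish with ordinary steps.
We do not prove a parallel speedup, and lines~\ref{ln:probe} and~\ref{ln:final} use
exact, synchronous gradients.

\paragraph{Limitations.}
The exponents in~\eqref{eq:params} were chosen to make the proof easy to check and are
far too large for practice. We do not know whether the bound can be made polynomial
when many coordinates have breakpoints. Assumption~\ref{as:reg} also excludes some
closed regularizers, such as a rank constraint imposed directly on a matrix.

\section{Conclusion}

For problem~\eqref{eq:problem}, worst-case theory gives sublinear rates to stationary
points. We have shown that after a small random tilt, and for piecewise smooth
regularizers, one gets a linear rate to a strict local minimizer, at a polynomial or
quasi-polynomial initial cost. The method finds a well-conditioned minimizer even if
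the problem has many badly conditioned ones, because the objective cannot keep
decreasing quickly along a random walk of tilts. The same reasoning makes exact
combinatorial local search tractable in the smoothed model.

\section*{Appendix}
\appendix

\section{Proof of Lemma~\ref{lem:break}}

Let $b(u)$ be the number of blocks $j$ with $\dist(y^K_j,\Sigma_j)\le u$. We first show
that $b$ halves between two scales whose ratio is polynomial.

\begin{lemma}[Halving]\label{lem:halve}
Let $W\in\{1,\dots,T\}$ and suppose $t=s\sqrt W\le Q^{-14}$. Then
\[
\PP\bigl(b(Q^{-5}t)>\tfrac12\,b(3Q^4t)\bigr)\le2Q^{-2}.
\]
\end{lemma}

\begin{proof}
\emph{Localization.} Write $(\bar y,\bar x)=(y^{K-W},x^{K-W})$ and $D=Q^4t\le Q^{-10}$.
By~\eqref{eq:output},
\[
\|y^K-\bar y\|\le\tfrac32\|x^K-\bar x\|+\|v^K-v^{K-W}\|+4\eta .
\]
Hence~\eqref{eq:stable} gives
\[
\EE\bigl[\|x^K-\bar x\|+\|y^K-\bar y\|\bigr]\le15Qt+\sqrt n\,t+4\eta\le Q^2t .
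\]
The event $\mathcal E=\{\|x^K-\bar x\|+\|y^K-\bar y\|\le D\}$ therefore fails with
probability at most $Q^{-2}$.

Condition on $K$ and on the history through stage $K-W$. Then $v^K$ is Gaussian with
covariance $t^2I$. Let $\mathcal I$ be the set of blocks $j$ for which $\bar y_j$ is
within $2D$ of a breakpoint, and call that unique breakpoint $\beta_j$. On
$\mathcal E$ we have $|\mathcal I|\le b(3D)$. Also, each block counted by $b(Q^{-5}t)$
lies in $\mathcal I$ and satisfies
\begin{equation}\label{eq:close}
|y^K_j-\beta_j|\le Q^{-5}t .
\end{equation}
Put $c=\lfloor|\mathcal I|/2\rfloor+1$. It suffices to bound by $Q^{-2}$ the conditional
probability that $\mathcal E$ holds and at least $c$ blocks of $\mathcal I$
satisfy~\eqref{eq:close}.

\emph{Linearization.} Let $\bar P$ be the branch at $(\bar y,\bar x)$. On $\mathcal E$,
Assumption~\ref{as:reg}(a) gives $x^K=\bar P(y^K)$. For each sign pattern
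$\omega\in\{\pm\}^{\mathcal I}$, define an affine map $\bar P^\omega$ block by block.
For $j\notin\mathcal I$, take the first-order expansion of $\bar P_j$ at $\bar y_j$. For
$j\in\mathcal I$, take the one-sided expansion at $\beta_j$ on side $\omega_j$. Set
\[
A^\omega(y)=y-S(\bar x)-(I-\nabla^2f(\bar x))(\bar P^\omega(y)-\bar x).
\]
These affine maps are fixed by the conditioning and are $2\Lambda$-Lipschitz.

On $\mathcal E$, choose $\omega$ to record the sides on which the $y^K_j$ lie. The Taylor
error in each block is at most $\frac\Lambda2(3D)^2$, so
$\|x^K-\bar P^\omega(y^K)\|\le\frac92\Lambda\sqrt nD^2$. The Taylor error of $S$ is at
most $\frac\Lambda2D^2$. Together with~\eqref{eq:output}, this gives
\begin{equation}\label{eq:affine}
\|v^K-A^\omega(y^K)\|\le2\eta+8\Lambda^{3/2}D^2\le2\eta+Q^9t^2\le3Q^{-5}t .
\end{equation}

\emph{Union bound.} Suppose~\eqref{eq:close} holds on a set
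$\mathcal I'\subseteq\mathcal I$ of size $c$. Then $y^K$ is within $\sqrt nQ^{-5}t$ of the
affine subspace $\{y:y_j=\beta_j\text{ for }j\in\mathcal I'\}$. The image of this
subspace under $A^\omega$ has codimension at least $c$. By~\eqref{eq:affine}, the
distance from $v^K$ to that image is at most
\[
3Q^{-5}t+2\Lambda\sqrt nQ^{-5}t\le Q^{-4}t .
\]
For fixed $(\omega,\mathcal I')$, this event confines each of $c$ independent Gaussian
coordinates of variance $t^2$ to an interval of length $2Q^{-4}t$. Its probability is at
most $Q^{-4c}$. There are at most $4^{|\mathcal I|}\le16^c$ pairs $(\omega,\mathcal I')$.
The total probability is thus at most $(16Q^{-4})^c\le Q^{-2}$.
\end{proof}

If $q=0$, then (R1) always holds. Otherwise apply Lemma~\ref{lem:halve} with
$W_i=Q^{20i}\le T$ and $t_i=Q^{10i}s\le Q^{-14}$, for $i=1,\dots,p$. We have
$3Q^4t_i\le Q^{-5}t_{i+1}$. Outside an event of probability $2pQ^{-2}$, the $p$
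inequalities can therefore be chained to give
\[
b(Q^5s)=b(Q^{-5}t_1)\le2^{-p}\,b(3Q^4t_p)\le2^{-p}q<1 .
\]
This is (R1). \qed

\section{Proof of Lemma~\ref{lem:probe}}

Condition on $K$ and on the history through stage $K$. Suppose that (R1) holds and that
(R2) or (R3) fails. We show that
\begin{equation}\label{eq:biggain}
\PP\bigl(G(K,K+1)>Q^3s^2\mid\text{history}\bigr)\ge\tfrac17 .
\end{equation}
This proves the lemma, because the unconditional probability is at most $Q^{-2}$
by~\eqref{eq:gain} with $W=1$.

Set $(y^{(0)},x^{(0)})=(y^K,x^K)$. In this proof, $(y^{(i)},x^{(i)})$ for $1\le i\le N$
denotes the $i$th step of line~\ref{ln:probe} in stage $K+1$. Put
$y^{(N+1)}=S(x^{(N)})+v^{K+1}$ and $d^i=y^{(i+1)}-y^{(i)}$. Then
\[
\|d^0-s\xi^{K+1}\|\le2\eta,\qquad d^i=S(x^{(i)})-S(x^{(i-1)})\quad(1\le i\le N).
\]
For any unit vector $u$ fixed by the history, the event
\[
\mathcal A_u=\{\dotp{u,\xi^{K+1}}\ge1,\ \|\xi^{K+1}\|\le Q\}
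\]
has probability at least $0.158-n/Q^2\ge\frac17$. On this event,
\begin{equation}\label{eq:kick}
\dotp{u,d^0}\ge0.9s,\qquad\|d^0\|\le2Qs .
\end{equation}
Suppose that $\mathcal A_u$ occurs and that $G(K,K+1)\le Q^3s^2$. By~\eqref{eq:descent},
\begin{equation}\label{eq:smallsteps}
\sum_{i=1}^N\|x^{(i)}-x^{(i-1)}\|^2\le4Q^3s^2,\qquad\sum_{i=1}^N\|d^i\|^2\le9Q^3s^2 .
\end{equation}
In particular, each $\|x^{(i)}-x^{(i-1)}\|$ and each $\|d^i\|$ is at most $Q^2s$. In both
cases below, we choose $u$ so that this is impossible. That gives~\eqref{eq:biggain}.

\emph{Case 1: (R2) fails.} By Assumption~\ref{as:reg}(a), there are $y'$ and
$x'\in\prox_r(y')$ with $\|y'-y^K\|\le s/2$ and $\|x'-x^K\|>1/\Lambda$. Let $u$ be the
direction of $x'-x^K$. By~\eqref{eq:kick}, we have $\dotp{u,y^{(1)}-y'}\ge0.4s$ and
$\|y^{(1)}-y'\|\le3Qs$. Hence
\[
\dotp{x'-x^{(1)},\,y^{(1)}-y'}\ge\frac{0.4s}\Lambda-3Q^3s^2>0 .
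\]
This contradicts the monotonicity of $\prox_r$.

\emph{Case 2: (R3) fails.} Let $u$ be a unit left eigenvector of $BJ$ with eigenvalue
$\lambda\ge1-1/N$. By~\eqref{eq:kick}, \eqref{eq:smallsteps} and the Cauchy--Schwarz
inequality, for $i\le N$,
\[
\|x^{(i)}-x^K\|\le2Q^{7/2}s\le Q^4s,\qquad
\|y^{(i)}-y^K\|\le2Qs+3Q^{7/2}s\le Q^4s .
\]
Thus $x^{(i)}=P(y^{(i)})$ by Assumption~\ref{as:reg}(a). By (R1), the Jacobian of $P$ is
$\Lambda$-Lipschitz on the ball of radius $Q^4s$ about $y^K$. Consequently, for
$1\le i\le N$,
\[
\|x^{(i)}-x^{(i-1)}-Jd^{i-1}\|\le\Lambda Q^6s^2,\qquad
\|d^i-B(x^{(i)}-x^{(i-1)})\|\le\Lambda Q^6s^2 .
\]
It follows that $\|d^i-BJd^{i-1}\|\le Q^7s^2$. The numbers $a_i=\dotp{u,d^i}$ therefore
satisfy $a_i\ge\lambda a_{i-1}-Q^7s^2$. By induction, for $i\le N$,
\[
a_i\ge(1-1/N)^i\,0.9s-iQ^7s^2\ge\frac{0.9s}4-Q^{11}s^2\ge\frac s5 .
\]
Then $\sum_{i=1}^N\|d^i\|^2\ge Q^4s^2/25>9Q^3s^2$, which
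contradicts~\eqref{eq:smallsteps}. \qed

\section{Proof of Lemma~\ref{lem:local}}

Write $v=v^K$. By (R2), as long as $\|y-y^K\|\le s/2$, a step on $F_v$ acts on $y$ by the
map
\[
\Psi(y)=S(P(y))+v .
\]
By (R1), this map is $C^1$ on that ball, and
\[
\|D\Psi(y)-BJ\|\le(\Lambda^3+\tfrac32\Lambda)\|y-y^K\|\le Qs .
\]
We use the norm $\|y\|_*=\|B^{-1/2}y\|$, for which
$\frac23\|y\|^2\le\|y\|_*^2\le2\|y\|^2$. The operator norm of $BJ$ in this norm is
$\|B^{1/2}JB^{1/2}\|$, which is less than $1-1/N$ by (R3). Hence the Lipschitz constant of
$\Psi$ in $\|\cdot\|_*$ is at most
\[
1-\frac1N+\sqrt3\,Qs\le1-\frac1{2N}.
\]

\emph{Linear convergence.} Let $V=\{y:\|y-y^K\|_*\le8N\eta\}$. Its Euclidean radius is at
most $10N\eta=10s/Q\le s/2$. By~\eqref{eq:output},
$\|\Psi(y^K)-y^K\|_*\le2\sqrt2\,\eta<4\eta$. Thus $\Psi$ maps $V$ into its interior and
has a fixed point $y^*$ there. Put $x^*=P(y^*)$. The steps from $x^K=P(y^K)$ are
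$x^{(i)}=P(\Psi^i(y^K))$, so
\[
\|x^{(i)}-x^*\|\le10\Lambda N\eta\Bigl(1-\frac1{2N}\Bigr)^i\le\Bigl(1-\frac1{2Q^4}\Bigr)^i .
\]

\emph{Local minimality.} Let $x\in\dom r$ be close enough to $x^*$ that $y^+=S(x)+v$ lies
in $V$. This holds near $x^*$ because $S(x^*)+v=y^*$. The steps from $x$ begin with
$x^+=P(y^+)$ and converge to $x^*$. By~\eqref{eq:descent} and lower semicontinuity,
\[
F_v(x)-F_v(x^*)\ge\tfrac14\|x^+-x\|^2 .
\]
The contraction gives $\|y^+-y^*\|_*\le2N\|\Psi(y^+)-y^+\|_*$, and
$\Psi(y^+)-y^+=S(x^+)-S(x)$. Hence $\|y^+-y^*\|\le6N\|x^+-x\|$, and
\[
\|x-x^*\|\le(1+6\Lambda N)\|x^+-x\|\le\tfrac12Q^5\|x^+-x\| .
\]
Therefore $F_v(x)-F_v(x^*)\ge Q^{-10}\|x-x^*\|^2$. \qed

\section{Proof of Theorem~\ref{thm:discrete}}\label{app:discrete}

Set
\[
a=\frac{\delta\sigma}{6\sqrt n},\qquad M=\Delta+\sigma\sqrt n,\qquad
T=\Bigl\lceil\Bigl(\frac{14M}{a\delta}\Bigr)^2\Bigr\rceil,\qquad s=\frac a{\sqrt T}.
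\]
Draw $K$ and the tilts $v^0,\dots,v^K=v$ as in Algorithm~\ref{alg:walk}, and let $x^{-1}$
be the given point of $X$. In stage $k$, start from $x^{k-1}$ and move to a best neighbor
for as long as this lowers $F_{v^k}$ by at least $s$. Call the result $x^k$. Return $x^K$,
but abort if the total number of moves would exceed $T$. The algorithm makes $O(T)$ oracle
calls, which is the stated bound.

By the proof of Lemma~\ref{lem:reverse}, passing to the forward model changes
probabilities by at most $s\sqrt{2nT}/\sigma\le\delta/4$. In that model, run stages
$0,\dots,2T+1$ without aborting. Each increment of the tilt is centered and independent of
the current point, so
\begin{align*}
\sum_{k=0}^{2T+1}\EE\,G(k-1,k)
&=\EE\bigl[F_{v^0}(x^{-1})-F_{v^{2T+1}}(x^{2T+1})\bigr]\\
&\le\Delta+\EE\|v^{2T+1}-v^0\|_1\le\Delta+\sqrt3\,na\le M .
\end{align*}
Every move gains at least $s$. The expected total number of moves is therefore at most
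$M/s\le\delta T/14$. This has two consequences. The algorithm aborts with probability at
most $\delta/14$. Also, since $K$ is uniform and independent of the stages, stage $K+1$
makes a move with probability at most $\delta/14$.

Now suppose $x^K$ has a neighbor $x'$ with $F_{v^K}(x')<F_{v^K}(x^K)$. Since
$\|x'-x^K\|\ge1$, the event $\dotp{\xi^{K+1},x'-x^K}\ge1$ has conditional probability at
least $\frac17$. On that event $F_{v^{K+1}}(x')<F_{v^{K+1}}(x^K)-s$, so stage $K+1$ makes
a move. Hence $x^K$ has an improving neighbor with probability at most $\delta/2$. The
total failure probability is at most $\delta/4+\delta/14+\delta/2<\delta$. \qed

\end{document}
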